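\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\def\C{{\bf C}} \def\Z{{\bf Z}} \def\Q{{\bf Q}} \def\R{{\bf R}}
\def\A{{\cal A}} \def\cR{{\cal R}} \def\cG{{\cal G}} \def\cJ{{\cal J}}
\def\a{\alpha} \def\b{\beta} \def\g{\gamma} \def\la{\lambda}
\def\wB{\widetilde{B}} \def\wX{\widetilde{X}}
\def\UT{{\rm UT}} \def\Conf{{\rm Conf}}
\newcommand{\point}[1]{\bigskip\noindent{\large\bf #1}}
\newcommand{\Proof}{\noindent{\bf Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\Large\bf Nilpotent subgroups of fundamental groups\\ of arrangements}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\section{Introduction}

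This note shows that every finitely generated nilpotent group, with or without torsion, embeds in the fundamental group of the complement to an arrangement of complex lines. The precise statement is Theorem 4.1. As a consequence, any finite nilpotent group can act faithfully on a $D$-module smooth along an arrangement while acting trivially on all the quiver $D$-modules of Khoroshkin and Schechtman \cite{KhS}; see Corollary 5.2.

Already the occurrence of finite cyclic groups is a problem of Falk and Randell \cite[Problem 2.3]{FR}. It is listed as open by Koberda and Suciu \cite{KoS}, who exclude torsion for graphic arrangements. Torsion is known to occur in lower central quotients \cite{AGV}. The closest earlier result on nilpotent subgroups is infinitesimal. Roos \cite{Ro} found an infinite-dimensional abelian ideal in the holonomy Lie algebra of an arrangement of eight planes, and computed, up to degree 15, a two-step nilpotent ideal for the MacLane arrangement.

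Several tools are borrowed. Proposition 2.3 extends a commutation property from \cite{KoS} to non-linear hypersurfaces. The winding numbers of 5.2 are close in spirit to the linking invariant of \cite{AFG}. Mutations of Stokes matrices and their Thom--Sebastiani product are classical \cite{Du,Ga,ST}; we prove the version that we need. Proposition 4.2(ii) resembles relations of L\"onne \cite{Lo}, and the argument of Proposition 4.4 goes back to Milnor \cite{Mi}.

\section{Fibre groups}

\noindent{\large\bf 2.1.} Let $B$ be a smooth connected complex algebraic variety, and let $f_v$, $v\in V$, be finitely many pairwise different regular functions on $B$. We call the elements of $V$ {\it letters}. Put
$$X=\{(z,t)\in B\times\C:\ t\ne f_v(z)\ \mbox{for all}\ v\in V\}.$$
Let $B^\circ\subset B$ be the open set where the values $f_v(z)$ are pairwise different, and put
$$\Delta=\ker\bigl(\pi_1(B^\circ)\to\pi_1(B)\bigr).$$
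This group is normally generated by meridians of the components of $B\setminus B^\circ$.

Base points in the fibres of $X\to B$ are taken on the section $t=-\sqrt{-1}\,(1+\sum|f_v(z)|)$. Let $F$ be the fundamental group of the fibre over a point $z_0\in B^\circ$. The group $\pi_1(B^\circ)$ acts on $F$ through the pure braid group.

If the numbers $f_v(z_0)$ have different real parts, we order the letters by these real parts. The free group $F$ then has a {\it standard basis} $h_v$. The loop $h_v$ ascends the vertical ray ending at $f_v(z_0)$, turns round this point and returns. We orient the loops so that their product in increasing order is a simple loop round all the points. Commutators are $[g,h]=ghg^{-1}h^{-1}$.

\begin{definition}
The fibre group $N=N(B,V)$ is the image of $F$ in $\pi_1(X)$.
\end{definition}

\begin{proposition}
{\em (i)} We have $\pi_1(X)=N\rtimes\pi_1(B)$, and $N$ is the quotient of $F$ by the relations $\mu(g)=g$ for $\mu\in\Delta$, $g\in F$.

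{\em (ii)} For $V'\subset V$, the group $N(B,V')$ is the quotient of $N(B,V)$ by the meridians of the letters outside $V'$.
\end{proposition}

\Proof (i) Over $B^\circ$ the space $X$ is a bundle with a section, so its fundamental group there is $F\rtimes\pi_1(B^\circ)$. The rest of $X$ consists of one irreducible hypersurface over each component of $B\setminus B^\circ$. The meridians of these hypersurfaces can be taken in the section. Hence $\pi_1(X)$ is the quotient of $F\rtimes\pi_1(B^\circ)$ by the normal closure of $\Delta$.

(ii) Forgetting letters enlarges $B^\circ$. This induces a surjection on $\pi_1(B^\circ)$, hence on $\Delta$, compatible with the surjection of the free groups. \qed

\point{2.2.} The fibre group does not change when the parameters of the functions $f_v$ are treated as variables. Let $T$ be a smooth connected variety, let $\wB\subset T\times\C^d$ be a dense Zariski open set, and let $f_v$ be functions on $\wB$ as above. Write $B_c$ for the fibre of $\wB$ over $c\in T$.

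\begin{proposition}
Suppose that every component of $\wB\setminus\wB^\circ$ dominates $T$. Then for all $c$ in a dense Zariski open subset of $T$ the natural map $N(B_c,V)\to N(\wB,V)$ is an isomorphism.
\end{proposition}

\Proof By Proposition 2.1 it is enough to show that $\Delta(B_c)\to\Delta(\wB)$ is surjective.

A morphism of complex varieties is a locally trivial fibration over a dense Zariski open subset of the target \cite[Corollaire 5.1]{Ve}. Choose such a subset $T'\subset T$ for both $\wB$ and $\wB^\circ$. Let $B'$ and $B'^\circ$ be its preimages, and let $c\in T'$.

An element of $\Delta(B')$ dies in $\pi_1(T')$, so it comes from some $\mu\in\pi_1(B_c^\circ)$. The image of $\mu$ in $\pi_1(B_c)$ is the boundary of a class in $\pi_2(T')$. After correcting $\mu$ by the boundary of the same class in $\pi_1(B_c^\circ)$, we get $\mu\in\Delta(B_c)$. Thus $\Delta(B_c)\to\Delta(B')$ is surjective.

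The map $\pi_1(B'^\circ)\to\pi_1(\wB^\circ)$ is surjective, so the image of $\Delta(B')$ is normal. Every component of $\wB\setminus\wB^\circ$ meets $B'$, so this image contains a meridian of every component. It is therefore all of $\Delta(\wB)$. \qed

\point{2.3.} The additional variables will be used in the following way.

\begin{proposition}
Let $W$ be the complement to finitely many irreducible hypersurfaces in $\C^d$. Let $x,x'$ be two coordinates such that no equation of these hypersurfaces involves both. Let $K$, respectively $K'$, be the normal subgroup of $\pi_1(W)$ generated by the meridians of the hypersurfaces whose equations involve $x$, respectively $x'$. Then $[K,K']=1$.
\end{proposition}

\Proof Forget $x$ and $x'$. Over a dense Zariski open subset of $\C^{d-2}$, the space $W$ is the fibre product of two bundles. Their fibres are a punctured $x$-line $C$ and a punctured $x'$-line $C'$. In the fundamental group of this fibre product the images of $\pi_1(C)$ and $\pi_1(C')$ are normal and commute. The same holds in its quotient $\pi_1(W)$. The first image contains a meridian of each hypersurface involving $x$, so it contains $K$. Likewise the second contains $K'$. \qed

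\section{Theta arrangements}

\noindent{\large\bf 3.1.} Let $I$ be a finite set with at least two elements. The graph $\Theta_I$ consists of two vertices, called hubs, joined by internally disjoint paths of length four, one for each $\a\in I$. Let $u_\a$ be the midpoint of the path $\a$, and let $e_\a$ be the edge at $u_\a$ on the side of the first hub. Colour the hubs and the midpoints white and the other vertices black.

Give each vertex $u$ a parameter $c_u\in\C$. Let $T_I$ be the space of parameters such that $c_u\ne c_{u'}$ whenever $u$ and $u'$ are at distance one or two. On the plane with coordinates $(r,s)$ put
$$\ell_u=r+c_us,\qquad B_c=\{(r,s):\ \ell_u\ne0\ \mbox{for all}\ u\}.$$
Let $\wB_I\subset T_I\times\C^2$ be the union of the $B_c$.

The set of letters $V_I$ consists of two symbols $a,b$ and the edges of $\Theta_I$. For an edge $e$ with black end $u$ and white end $u'$ we put
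\begin{equation}
f_a=0,\qquad f_b=s,\qquad f_e=\frac{\ell_u}{c_u-c_{u'}}=s+\frac{\ell_{u'}}{c_u-c_{u'}}.
\end{equation}
For fixed $c$ the space $X$ is the complement to an arrangement of planes in $\C^3$, which we call a {\it theta arrangement}. On $B_c$ the function $f_e$ never equals $f_a$ or $f_b$, and
\begin{equation}\label{ratio}
\frac{f_e-f_a}{f_e-f_b}=\frac{\ell_u}{\ell_{u'}}.
\end{equation}

\begin{proposition}
{\em (i)} Two different letters give the same function on $B_c$ only for $c$ in a subset of codimension two in $T_I$.

{\em (ii)} Let $V'$ consist of $a,b$ and a set of edges containing no cycle. Let $\Conf$ be the space of configurations of distinct points of $\C$ indexed by $V'$, with the point $a$ at the origin. The rational map $(f_p)_{p\in V'}$ from $\wB_I$ to $\Conf$ is birationally equivalent to a projection $\Conf\times\C^d\to\Conf$.
\end{proposition}

\Proof (i) Two edges give the same function only if their black ends have equal parameters and their white ends have equal parameters. For adjacent edges this is excluded in $T_I$. For disjoint edges these are two independent conditions.

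(ii) For $s\ne0$ the functions $r,s,\ell_u$ are coordinates on $\wB_I$. The edges in $V'$ and all the vertices of $\Theta_I$ form a forest. So we may replace the $\ell_u$ by the ratios (\ref{ratio}) for $e\in V'$, together with one $\ell_u$ from each component of the forest. These ratios and $s$ are birational coordinates on $\Conf$. \qed

\point{3.2.} Take a generic real $c$ and a real base point $(r,s)\in B_c^\circ$ with $s/r$ very small. The sign of $s$ is arbitrary. Put $N_I=N(B_c,V_I)$. At the point $(r,0,0)$ the planes $t=f_a$ and $t=f_b$ cross, and no other plane is present. Therefore
\begin{equation}\label{ab}
[h_a,h_b]=1\quad\mbox{in}\ N_I.
\end{equation}
Let $K(\a)\subset N_I$ be the normal subgroup generated by the $h_e$ for the two edges $e$ at $u_\a$. For $g\in F$ let $n_e(g)$ be the exponent sum of $h_e$ in $g$. Order the set $I$, and let $\a_0$ be its first element.

\begin{proposition}
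There are elements $x_\a\in K(\a)$, $\a\in I$, with
\begin{equation}\label{prod}
\prod_{\a\in I}x_\a=1,
\end{equation}
such that $x_{\a_0}$ is conjugate to $[h_a,gh_bg^{-1}]$, where $n_e(g)=\pm1$ for $e=e_{\a_0}$ and $n_e(g)=0$ for all other edges.
\end{proposition}

\Proof Let $\varphi$ be a pure braid in which the point $e_{\a_0}$ travels once round the point $b$ and all other points are at rest. Let $x_{\a_0}$ be the image in $N_I$ of $\varphi([h_a,h_b])\in F$. We have $\varphi(h_p)=g_ph_pg_p^{-1}$, where for $e\ne p$ the number $n_e(g_p)$ is, up to sign, the linking number of the strands $e$ and $p$. So $x_{\a_0}$ has the stated form, with $g=g_a^{-1}g_b$. The braid $\varphi$ acts trivially modulo $h_{e_{\a_0}}$, so $x_{\a_0}\in K(\a_0)$ by (\ref{ab}).

Let $V'$ be obtained from $V_I$ by removing the edges at all $u_\a$ with $\a\ne\a_0$. The remaining edges contain no cycle. By Propositions 2.1(ii), 2.2 and 3.1(i),
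$$N_I\Big/\prod_{\a\ne\a_0}K(\a)=N(B_c,V')=N(\wB_I,V').$$
The relations of the last group are invariant under the monodromy over $\wB_I^\circ$. By Proposition 3.1(ii) this monodromy is the whole pure braid group on $V'$. Since $[h_a,h_b]$ is a relation, so is $\varphi([h_a,h_b])$. Hence $x_{\a_0}^{-1}\in\prod_{\a\ne\a_0}K(\a)$, and this defines the other $x_\a$. \qed

\section{Sums of arrangements and nilpotent subgroups}

\noindent{\large\bf 4.1. The arrangement $\A(m,k)$.}

\bigskip

Fix $k\ge1$, and let $m=0$ or $m\ge2$; as usual $\Z/0=\Z$. For $m=0$ let $Y$ be a triangulated two-sphere. For $m\ge2$ let $Y$ be a triangulation of a disc attached to a circle by the $m$-fold covering. Let $I^0,I^1,I^2$ be the sets of vertices, edges and triangles of $Y$. A {\it flag} is a triple $(\a,\b,\g)\in I^0\times I^1\times I^2$ of pairwise incident simplices.

For a finite set $I$, let $H_I$ be the abelian group with generators $\theta_\a$, $\a\in I$, and the single relation $\sum\theta_\a=0$.

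\begin{proposition}
The quotient of $H_{I^0}\otimes H_{I^1}\otimes H_{I^2}$ by all $\theta_\a\otimes\theta_\b\otimes\theta_\g$ such that $(\a,\b,\g)$ is not a flag is isomorphic to $\Z/m$. It is generated by any flag.
\end{proposition}

\Proof The quotient is generated by the flags, that is, by the triangles of the barycentric subdivision of $Y$. The relations say that the triangles containing a given edge of the subdivision sum to zero. Orient the triangles by ordering their vertices by dimension. Then these sums are, up to sign, the coboundaries of the edges. So the quotient is $H^2(Y,\Z)=\Z/m$, which is generated by the cochain dual to any triangle. \qed

Put $n=3k$ and divide the indices $j=1,\dots,n$ into {\it blocks} $\{3i-2,3i-1,3i\}$. In each block let the sets $I_j$ be $I^0,I^1,I^2$, in this order. For each $j$ take a theta arrangement for $I_j$, with its own parameters $c^j$ and its own coordinates $(r_j,s_j)$. Put
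$$B=\prod_jB_{c^j},\qquad V=\prod_jV_{I_j},\qquad f_v=\sum_jf_{v_j}(r_j,s_j).$$
Call a letter $v\in V$ {\it omitted} if there are two indices $j\ne j'$ in one block such that $v_j$ is an edge at $u_\a$, $v_{j'}$ is an edge at $u_\b$, and the simplices $\a,\b$ are not incident.

We choose the parameters and a base point $z_0\in B$ as follows. In each factor they are as in 3.2. In each block $s_{3i-2}>0$ and $s_{3i-1}<0$. Subject to these open conditions, they are rational and avoid finitely many proper algebraic subsets, so that Proposition 2.2 applies whenever we use it and

\smallskip
{\it (a)} the numbers $f_v(z_0)$, $v\in V$, are pairwise different;

{\it (b)} at $z_0$, no ratio $(f_p-f_{p'})/(f_p-f_{p''})$ formed from three different letters of one factor equals such a ratio in another factor.
\smallskip

\noindent Condition {\it (b)} can be met because these ratios are non-constant on $\wB_{I_j}$, by Proposition 3.1(ii).

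\begin{definition}
The arrangement $\A(m,k)$ in $\C^{2n+1}$ consists of the hyperplanes $\ell_u(r_j,s_j)=0$ of all the factors, and of the hyperplanes $t=f_v$ for the letters $v$ which are not omitted.
\end{definition}

Let $X$ be its complement, $G=\pi_1(X)$, and $N\subset G$ the fibre group. Write $\UT_{k+1}$ for the group of upper unitriangular matrices of size $k+1$.

\begin{theorem}
{\em (i)} The group $G$ has a nilpotent normal subgroup which contains $\UT_{k+1}(\Z/m)$.

{\em (ii)} For every finitely generated nilpotent group $\Gamma$ there is an arrangement of lines in $\C^2$, defined over $\Q$, such that $\Gamma$ embeds in a nilpotent normal subgroup of the fundamental group of its complement.
\end{theorem}

The proof has two halves. In the rest of this section we construct a homomorphism $\UT_{k+1}(\Z/m)\to N$. Each factor contributes an abelian normal subgroup of $G$, and each block contributes an element killed by $m$. In Section 5 we construct a representation of $N$ which shows that this homomorphism is injective.

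\point{4.2. Commuting subgroups.}

\bigskip

For $\a\in I_j$ let $K_j(\a)\subset N$ be the normal subgroup of $G$ generated by the $h_v$ such that $v_j$ is an edge at $u_\a$. Call two letters $v,w$ {\it incomparable} if, at $z_0$, the differences $f_{v_j}-f_{w_j}$ include a positive and a negative number.

\begin{proposition}
{\em (i)} The groups $K_j(\a)$ and $K_j(\b)$ commute for $\a\ne\b$. The groups $K_j(\a)$ and $K_{j'}(\b)$ commute if $j\ne j'$ lie in one block and $\a,\b$ are not incident.

{\em (ii)} If $v$ and $w$ are incomparable and not omitted, then $[h_v,h_w]=1$ in $G$.

{\em (iii)} For each $j$ the rule $h_p\mapsto h_{(b,\dots,b,p,a,\dots,a)}$, with $p$ in the place $j$, defines a homomorphism $N_{I_j}\to N$.
\end{proposition}

\Proof (i) Let all the parameters vary in $T=\prod T_{I_j}$, and let $\wX$ be the resulting total space. A difference $f_v-f_w$ vanishes identically on a fibre over $T$ only if each $f_{v_j}-f_{w_j}$ does. By Proposition 3.1(i) this happens only in codimension at least two in $T$. So every component of the divisor $f_v=f_w$ dominates $T$. By Proposition 2.2 the map $G\to\pi_1(\wX)$ is injective on $N$.

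The space $\wX$ is the complement in an affine space to three kinds of hypersurfaces: $c^j_u=c^j_{u'}$ for $u,u'$ at distance one or two; $\ell_u(r_j,s_j)=0$; and the closures of the graphs $t=f_v$. The equation of such a graph involves $c^j_u$ exactly when $v_j$ is an edge at $u$.

Two midpoints are at distance four, so no equation involves both $c^j_{u_\a}$ and $c^j_{u_\b}$. In the second case, the letters involving both $c^j_{u_\a}$ and $c^{j'}_{u_\b}$ have been omitted. In both cases Proposition 2.3 applies.

(ii) For $\la\in\R_{>0}^n$ let $z_\la\in B$ be obtained from $z_0$ by multiplying its $j$-th component by $\la_j$. The convex subset $\{(z_\la,t):\ {\rm Im}\,t<0\}$ of $X$ can serve as a base point. The equations $f_v(z_\la)=f_w(z_\la)$ define walls in $\R_{>0}^n$. Off the walls we have standard generators $h_v(\la)\in G$.

Three letters cannot share a value along a wall. Indeed, $f_v-f_{v'}$ and $f_v-f_{v''}$ would then be proportional linear forms in $\la$, with a ratio different from $0$ and $1$. These forms would have at least two nonzero coefficients, contrary to {\it (b)}.

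Suppose that $f_v=f_w$ at a generic point $\la$ of a wall. Near the corresponding point $(z_\la,t)$, the space $X$ is the complement to two transversal hyperplanes, so its local fundamental group is $\Z^2$. Hence $h_v(\la)$ and $h_w(\la)$ commute, and they do not change when the wall is crossed. It follows that $h_v(\la)=h_v$ for all $v$ and all $\la$ off the walls. Incomparable letters do define a wall, so their generators commute.

(iii) Let $X_j$ be the complement to the $j$-th theta arrangement, and let $t_0$ be the value of $\sum_{j'<j}s_{j'}$ at $z_0$. Send $(r,s,t)\in X_j$ to the point with $j$-th component $\delta(r,s)$, the other components those of $z_0$, and last coordinate $t_0+\delta t$. By {\it (a)}, any compact subset of $X_j$ is sent into $X$ when $\delta>0$ is small. So every relation of $N_{I_j}$ holds among the corresponding elements $h_v(\la)$, where $\la=(1,\dots,\delta,\dots,1)$. We have just seen that $h_v(\la)=h_v$. \qed

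\point{4.3. The unitriangular relations.}

\bigskip

Let $x_{j,\a}\in K_j(\a)$ be the image of $x_\a$ under the homomorphism of Proposition 4.2(iii). Fix a flag $(\a,\b,\g)$ and put
\begin{equation}
y_i=\bigl[[x_{3i-2,\a},\,x_{3i-1,\b}],\,x_{3i,\g}\bigr],\qquad i=1,\dots,k.
\end{equation}
Let $M_j$ be the product of the centres of the groups $K_j(\a')$, $\a'\in I_j$. By Proposition 4.2(i) it is an abelian normal subgroup of $G$.

\begin{proposition}
{\em (i)} All $x_{j,\a'}$ lie in $M_j$, and $y_i\in M_{3i}$.

{\em (ii)} $y_i^m=1$.

{\em (iii)} $[y_i,y_{i'}]=1$ for $|i-i'|\ge2$.
\end{proposition}

\Proof (i) By (\ref{prod}), $x_{j,\a'}$ is a product of elements of the groups $K_j(\b')$ with $\b'\ne\a'$. So it is central in $K_j(\a')$. The second claim follows because $M_{3i}$ is normal.

(ii) For abelian normal subgroups $M,M'$, the commutator is a bilinear map $M\times M'\to M\cap M'$. Together with (\ref{prod}), this shows that
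$$\theta_{\a'}\otimes\theta_{\b'}\otimes\theta_{\g'}\longmapsto\bigl[[x_{3i-2,\a'},x_{3i-1,\b'}],x_{3i,\g'}\bigr]$$
defines a homomorphism on $H_{I^0}\otimes H_{I^1}\otimes H_{I^2}$. The inner commutator lies in $K_{3i-2}(\a')\cap K_{3i-1}(\b')$. By Proposition 4.2(i), the value is therefore trivial whenever two of $\a',\b',\g'$ are not incident. Now apply Proposition 4.1.

(iii) Let $i'\ge i+2$ and look at the coordinates in the block $i+1$. The element $y_i$ is a word in generators $h_v$ for which these coordinates are $(a,a,a)$. The element $y_{i'}$ is a word in generators $h_w$ for which they are $(b,b,b)$. Since $s_{3i+1}$ and $s_{3i+2}$ have opposite signs, such $v$ and $w$ are incomparable. \qed

\begin{proposition}
There is a homomorphism $\psi:\UT_{k+1}(\Z/m)\to N$ which sends the elementary matrix with entry $1$ in the place $(i,i+1)$ to $y_i$.
\end{proposition}

\Proof Let $\Gamma_k$ be the abstract group with generators $y_1,\dots,y_k$ and the following relations: (ii) and (iii) of Proposition 4.3, and, for each $i$, the commutativity of all conjugates of $y_i$. These relations hold in $N$. They also hold for the elementary matrices, so $\Gamma_k$ maps onto $\UT_{k+1}(\Z/m)$. We show by induction on $k$ that this map is injective.

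Let $P$ be the normal closure of $y_k$. Then $P$ is abelian and $\Gamma_k/P=\Gamma_{k-1}$. Write $P$ additively, and let $\delta_i=y_i-1$ act on it by conjugation. The subgroup $\delta_iP$ lies in the normal closure of $y_i$, on which $y_i$ acts trivially. So any product of the $\delta_i$ with a repeated index vanishes on $P$. Moreover $\delta_k=0$, $\delta_iy_k=0$ for $i\le k-2$, and $\delta_i$ commutes with $\delta_{i'}$ for $|i-i'|\ge2$. Hence $P$ is spanned by the $k$ elements
$$y_k,\quad\delta_{k-1}y_k,\quad\dots,\quad\delta_1\cdots\delta_{k-1}y_k,$$
which are killed by $m$. The group $P$ maps onto the last column $(\Z/m)^k$, so it does so isomorphically. \qed

\section{Stokes pairs and representations of fibre groups}

\noindent{\large\bf 5.1. Mutations.}

\bigskip

Consider points of $\C$ with different real parts, indexed by a set $V$ and ordered as in 2.1. Let $\cR$ be a ring with orthogonal idempotents $E_v$, $v\in V$, whose sum is $1$.

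\begin{definition}
A Stokes pair consists of elements
$$U\in1+\sum_{v<w}E_v\cR E_w,\qquad L\in1+\sum_{v>w}E_v\cR E_w.$$
\end{definition}

Let $q$ be a variable and put $S=U-qL$. Multiply formal expressions $1+x$, $x\in\cR[q^{\pm1}]$, by the rule
$$(1+x)\circ(1+y)=1+x+y+xSy,$$
and let $\cG(S)$ be the group of invertible expressions. If $1+x'$ is the inverse of $1+x$, then
\begin{equation}\label{conj}
(1+x)\circ(1+y)\circ(1+x')=1+(1+xS)\,y\,(1+Sx').
\end{equation}
Since $E_vSE_v=(1-q)E_v$, the expression $1-E_v$ has the inverse $1+q^{-1}E_v$. So we get a homomorphism
$$\rho:F\to\cG(S),\qquad\rho(h_v)=1-E_v.$$
For $v\ne w$, the elements $\rho(h_v)$ and $\rho(h_w)$ commute exactly when $E_vSE_w=E_wSE_v=0$. Equivalently, the entries of $U$ and $L$ between $v$ and $w$ vanish. Everything in this subsection remains true with $q=1$.

Let the points move so that two neighbours $v<w$ exchange their order. The standard basis changes in one element:

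\smallskip
{\it (I)} if $v$ passes below $w$, then $h_w$ is replaced by $h_vh_wh_v^{-1}$;

{\it (II)} if $w$ passes below $v$, then $h_v$ is replaced by $h_w^{-1}h_vh_w$.
\smallskip

\noindent Put $\sigma=E_vUE_w$ and $\tau=E_wLE_v$. Let $(g,g')$ be $(1-\sigma,1-\tau)$ in case {\it (I)} and $(1-\tau,1-\sigma)$ in case {\it (II)}. We call $(g'Ug,g'Lg)$ the {\it mutation} of $(U,L)$.

\begin{proposition}
The mutation is a Stokes pair for the new order. The map $1+x\mapsto1+gxg'$ is an isomorphism $\cG(g'Sg)\to\cG(S)$. It sends each $1-E_p$ to the value of $\rho$ on the new standard generator of the letter $p$.
\end{proposition}

\Proof Only the rows and columns $v,w$ are changed, and they are mixed with each other. On the diagonal block $\{v,w\}$ the pair $(1+\sigma,1+\tau)$ becomes $(1-\tau,1-\sigma)$. This proves the first claim. The second is immediate from the multiplication rule.

In case {\it (I)}, formula (\ref{conj}) gives
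$$\rho(h_vh_wh_v^{-1})=1-(E_w-\sigma)(E_w-\tau)=1-gE_wg',$$
and $gE_pg'=E_p$ for $p\ne w$. In case {\it (II)} it gives
$$\rho(h_w^{-1}h_vh_w)=1-(E_v-\tau)(E_v-\sigma)=1-gE_vg',$$
and $gE_pg'=E_p$ for $p\ne v$. \qed

Thus a generic path of configurations transports both the standard basis and the Stokes pair. Two transported generators have commuting images under the original $\rho$ exactly when the entries of the transported pair between their letters vanish.

\point{5.2. The Stokes pair of a theta arrangement.}

\bigskip

Consider the quiver with the set of vertices $V_I$ and with arrows $\iota_e:a\to e$ and $\pi_e:e\to b$ for each edge $e$ of $\Theta_I$. Put $[e]=\pi_e\iota_e$. Let $\cR_I$ be the path algebra of this quiver over $\Z$, modulo the relations
\begin{equation}\label{vertex}
\sum_{e\ni u}[e]=0\qquad\mbox{for every vertex $u$ of $\Theta_I$}.
\end{equation}
Along each path of $\Theta_I$ the classes $[e]$ agree up to alternating signs. Hence $E_b\cR_IE_a=H_I$, with $\theta_\a=[e_\a]$.

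At the base point of 3.2 take the unique Stokes pair with $U-L=\sum_e(\iota_e+\pi_e)$. Let $\rho_I$ be the corresponding homomorphism.

\begin{proposition}
{\em (i)} For $q=1$ and any $g\in F$,
$$\rho_I([h_a,gh_bg^{-1}])=1-\sum_en_e(g)[e],$$
and this element is central.

{\em (ii)} Take a path in $B_c^\circ$ from the base point to a point very near a generic point of the line $s=0$. After transport along a generic perturbation of this path of configurations, the entries of the Stokes pair between $a$ and $b$ vanish.
\end{proposition}

\Proof (i) For $q=1$ the element $S$ is the sum of the arrows, so $SE_b=0$ and $E_aS=0$. Write $\rho_I(g)^{-1}=1+x'$. Modulo the arrows the multiplication $\circ$ is addition, so $E_ex'E_e=n_e(g)E_e$. By (\ref{conj}),
$$\rho_I(gh_bg^{-1})=1-y,\qquad y=E_b+E_bSx'.$$
We have $E_aSy=0$ and $ySE_a=\sum_en_e(g)[e]$. The last element is annihilated by $S$ on both sides. The claim follows.

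(ii) The transported generators have the form $g_ah_ag_a^{-1}$ and $g_bh_bg_b^{-1}$. By rules {\it (I)} and {\it (II)}, the number $n_e(g_p)$ counts with signs how often $e$ passes below $p$.

At both ends of the path the letters $a,b$ are neighbours, and all ratios $\ell_u/\ell_{u'}$ are close to $1$. So $n_e(g_a^{-1}g_b)$ is, up to a sign independent of $e$, the number of turns made by $(f_e-f_a)/(f_e-f_b)$ round the origin. By (\ref{ratio}) this number is $d_u-d_{u'}$, where $u$ and $u'$ are the black and white ends of $e$, and $d_u$ is the number of turns of $\ell_u/\ell_{u_{\a_0}}$. Now (\ref{vertex}) gives
$$\sum_en_e(g_a^{-1}g_b)[e]=0.$$
By (i), the transported generators have commuting images for $q=1$. So the entries between $a$ and $b$ vanish. \qed

\point{5.3. The Stokes pair of a sum.}

\bigskip

We return to the notation of 4.1, and for the moment keep all the letters, including the omitted ones. Let $(U_j,L_j)$ be the pair of 5.2 for the factor $j$, and put
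$$\cR=\bigotimes_j\cR_{I_j},\qquad E_v=\bigotimes_jE_{v_j},\qquad U=\bigotimes_jU_j,\qquad L=\bigotimes_jL_j.$$
The entry $E_vUE_w$ vanishes unless $v_j\le w_j$ for all $j$, and $E_vLE_w$ vanishes unless $v_j\ge w_j$ for all $j$. So $(U,L)$ is a Stokes pair for the points $f_v(z_0)$. Let $\rho$ be the corresponding homomorphism.

\begin{proposition}
The homomorphism $\rho$ factors through $N(B,V)$. Likewise $\rho_I$ factors through $N_I$.
\end{proposition}

\Proof The argument works for any number of factors, so it covers both claims.

We first show that transport along a path in $B^\circ$ commutes with the tensor product. Regard the path as a path of $n$ independent configurations, and perturb it generically in $\prod_j\C^{V_{I_j}}$. It then crosses the walls ${\rm Re}\,f_v={\rm Re}\,f_w$ one at a time. At each wall some disjoint pairs of neighbours are exchanged. There are two cases.

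If $v$ and $w$ differ in at least two coordinates, the numbers ${\rm Re}\,(f_{v_j}-f_{w_j})$ are not all zero and sum to zero. So they take both signs. The entries between $v$ and $w$ then vanish, and the mutation changes nothing.

If $v$ and $w$ differ only in the coordinate $j$, two letters of the factor $j$ are exchanged, once for each choice $o$ of the other coordinates. Let $\sigma_j,\tau_j$ be the entries between these two letters in the factor $j$. The entries for the choice $o$ are $\sigma_j\otimes E_o$ and $\tau_j\otimes E_o$. The product of all these mutations is therefore the mutation of $(U_j,L_j)$, tensored with the other pairs.

By Proposition 2.1 we must now show that $\rho\mu=\rho$ for $\mu\in\Delta$. The group $\Delta$ is generated by loops which follow an arbitrary path to a point near a generic point $z$ of a component of $B\setminus B^\circ$, turn round this component, and return. We may assume that the different values among the $f_v(z)$ have different real parts. The turn conjugates each transported generator $h_v$ by a word in the transported generators $h_w$ with $f_w(z)=f_v(z)$. So it is enough to check that the transported entries vanish between any two such letters $v\ne w$.

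If $v$ and $w$ differ in at least two coordinates, the numbers ${\rm Re}\,(f_{v_j}-f_{w_j})$ take both signs at $z$, and the entries vanish as before. If they differ only in the coordinate $j$, then $\{v_j,w_j\}$ consists of two edges or equals $\{a,b\}$. The algebra $\cR_{I_j}$ has no nonzero elements between two different edges. For $\{a,b\}$ we use Proposition 5.2(ii). \qed

\begin{proposition}
There is $\nu_I\in\Z[q^{\pm1}]$ with $\nu_I(1)=\pm1$ such that $\rho_I(x_\a)=1+\nu_I\theta_\a$ for all $\a\in I$.
\end{proposition}

\Proof Let $J_\a\subset\cR_I[q^{\pm1}]$ be the ideal generated by the $E_e$ for the two edges at $u_\a$. It is spanned over $\Z[q^{\pm1}]$ by $\theta_\a$ and by $E_e,\iota_e,\pi_e$ for these two edges. We have $\rho_I(K(\a))\subset1+J_\a$. By (\ref{prod}),
$$\rho_I(x_\a)-1\in J_\a\cap\sum_{\b\ne\a}J_\b\subset\Z[q^{\pm1}]\,\theta_\a.$$
Write $\rho_I(x_\a)=1+\nu_\a\theta_\a$. Since $E_aSE_b=0$, relation (\ref{prod}) gives $\sum\nu_\a\theta_\a=0$. By the definition of $H_I$, all the $\nu_\a$ are equal. Finally $\nu_{\a_0}(1)=\pm1$ by Propositions 3.2 and 5.2(i). \qed

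\point{5.4. The embeddings.}

\bigskip

\noindent{\bf Proof of Theorem 4.1.} (i) Let $o_j=(b,\dots,b,a,\dots,a)$, with $j$ letters $b$, for $0\le j\le n$. The pairs $(U_j,L_j)$ have no entries between $a$ and $b$. Therefore
\begin{equation}\label{diag}
E_{o_j}SE_{o_j}=(1-q)E_{o_j},\qquad E_{o_j}SE_{o_{j'}}=0\quad\mbox{for}\ j\ne j'.
\end{equation}
Fix all coordinates but the $j$-th, and call this choice $o$. The map $1+x\mapsto1+x\otimes E_o$ is a homomorphism $\cG(U_j-qL_j)\to\cG(S)$. So Proposition 5.4 gives
$$\rho(x_{j,\a'})=1+\nu_{I_j}\,E_b\otimes\dots\otimes E_b\otimes\theta_{\a'}\otimes E_a\otimes\dots\otimes E_a.$$
The last tensor lies in $E_{o_j}\cR E_{o_{j-1}}$. By (\ref{diag}) such elements multiply like elementary triangular matrices, with a factor $1-q$ at each junction. Hence
\begin{equation}\label{top}
\rho\bigl([\dots[[y_1,y_2],y_3],\dots,y_k]\bigr)=1+\nu\,\theta,
\end{equation}
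where
$$\nu=\pm(1-q)^{n-1}\prod_j\nu_{I_j},\qquad\theta=(\theta_\a\otimes\theta_\b\otimes\theta_\g)^{\otimes k}\in E_{o_n}\cR E_{o_0}=\bigotimes_jH_{I_j}.$$

Let $\cJ\subset\cR$ be the ideal generated by the $E_v$ for the omitted letters $v$. The reduction $\bar\rho$ of $\rho$ modulo $\cJ$ kills the generators of these letters. By Propositions 5.3 and 2.1(ii) it is a homomorphism on $N$.

The subgroup $E_{o_n}\cR E_v\cR E_{o_0}$ is a tensor product. Its $j$-th factor is $\Z\cdot[v_j]$ if $v_j$ is an edge, and $H_{I_j}$ otherwise. So $E_{o_n}\cJ E_{o_0}$ is spanned by the tensors of generators which contain a non-incident pair in some block. By Proposition 4.1,
$$E_{o_n}(\cR/\cJ)E_{o_0}=(\Z/m)^{\otimes k}=\Z/m,$$
with generator $\theta$.

The Laurent polynomial $\nu$ is nonzero modulo every prime, because $\nu_{I_j}(1)=\pm1$. Also $\theta S\theta=0$. So the reduction of (\ref{top}) has order exactly $m$, or infinite order if $m=0$. The commutator in (\ref{top}) is the image under $\psi$ of a generator of the centre of $\UT_{k+1}(\Z/m)$. Thus $\bar\rho\psi$ is injective on the centre. Every nontrivial normal subgroup of a nilpotent group meets the centre, so $\bar\rho\psi$ and $\psi$ are injective.

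The image of $\psi$ lies in $M_1\cdots M_n$. This is a product of finitely many abelian normal subgroups, so it is normal and nilpotent.

(ii) We use three classical facts about a finitely generated nilpotent group $\Gamma$, see \cite{Se}. It is residually finite, its torsion subgroup is finite, and its quotient by this subgroup embeds in some $\UT_{k+1}(\Z)$.

Choose a finite quotient of $\Gamma$ into which the torsion subgroup injects. This quotient is a product of $p$-groups, and a finite $p$-group embeds in a unitriangular group over $\Z/p$ by its regular representation. So, for a large $k$ and a squarefree $m\ge2$, the group $\Gamma$ embeds in $\UT_{k+1}(\Z)\times\UT_{k+1}(\Z/m)$.

By (i), the product of the arrangements $\A(0,k)$ and $\A(m,k)$ has the required subgroup. A generic affine plane section of the complement has the same fundamental group \cite{HL}, and the plane can be taken rational. \qed

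\begin{corollary}
The group of $\A(m,1)$ contains the wreath product $(\Z/m)\wr\Z$. In particular it is not virtually torsion-free for $m\ge2$, and it contains a free abelian group of infinite rank for $m=0$.
\end{corollary}

\Proof Put $h=h_{o_3}$. The conjugates $h^dy_1h^{-d}$ commute and are killed by $m$, so we get a homomorphism $(\Z/m)\wr\Z\to G$. By (\ref{conj}), (\ref{diag}) and (\ref{top}),
$$\bar\rho(h^dy_1h^{-d})=1+q^d\nu\,\theta.$$
Since $\nu$ is nonzero modulo every prime, it is not a zero divisor in $(\Z/m)[q^{\pm1}]$. So the homomorphism is injective on the base of the wreath product. The image of the base lies in $[G,G]$, while the meridian $h$ has infinite order modulo $[G,G]$. \qed

Following \cite{KhS}, let ${\cal M}(\A)$ be the category of regular holonomic $D$-modules smooth along the stratification defined by $\A$, and let $EV_\A$ be the $D$-module attached to a quiver $V_\A$. The group $G$ acts on their restrictions to the open stratum by monodromy.

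\begin{corollary}
Every finite nilpotent group $\Gamma$ embeds in the group $G$ of an arrangement $\A$ in such a way that

{\em (i)} $\Gamma$ acts faithfully on some object of ${\cal M}(\A)$ with finite monodromy;

{\em (ii)} $\Gamma$ acts trivially on every quiver $D$-module $EV_\A$.
\end{corollary}

\Proof Embed $\Gamma$ in $\UT_{k+1}(\Z/m)\subset N$, with $\A=\A(m,k)$.

(i) The ring $\cR/\cJ$ is a finitely generated abelian group. So $\bar\rho$ remains injective on $\Gamma$ after reduction modulo $d$ and $q^d-1$, for a suitable $d\ge1$. The kernel of this reduction has finite index in the finitely generated group $N$. It therefore contains a characteristic subgroup $N'$ of finite index. The group $G=N\rtimes\pi_1(B)$ maps to the finite group $(N/N')\rtimes{\rm Aut}(N/N')$, injectively on $\Gamma$. Take the regular representation of this finite group, the corresponding regular connection on $X$, and its direct image.

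(ii) By the defining relations \cite[3.1]{KhS}, the restriction of $EV_\A$ to $X$ is a trivial bundle with a connection $d+\omega$. Here $\omega$ is a combination, with constant matrix coefficients, of the logarithmic differentials of the equations of the hyperplanes. Then $d+\kappa\omega$ is flat for all $\kappa\in\C$. The trace of the monodromy of an element of $\Gamma$ is continuous in $\kappa$ and takes finitely many values. So it equals its value at $\kappa=0$, which is the rank. A matrix of finite order with this trace is the identity. \qed

\noindent{\bf Remark.} Our finite subgroups lie in a product of abelian normal subgroups, so the method cannot produce a finite group which is not nilpotent. We do not know whether the symmetric group $S_3$ embeds in the group of an arrangement.

\begin{thebibliography}{99}

\bibitem{AFG} E. Artal Bartolo, V. Florens, B. Guerville-Ball\'e, A topological invariant of line arrangements, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 17} (2017), 949--968.

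\bibitem{AGV} E. Artal Bartolo, B. Guerville-Ball\'e, J. Viu-Sos, Fundamental groups of real arrangements and torsion in the lower central series quotients, Exp. Math. {\bf 29} (2020), 28--35.

\bibitem{Du} B. Dubrovin, Geometry of 2D topological field theories, Lecture Notes in Math. {\bf 1620} (1996), 120--348.

\bibitem{FR} M. Falk, R. Randell, On the homotopy theory of arrangements, II, Adv. Stud. Pure Math. {\bf 27} (2000), 93--125.

\bibitem{Ga} A. Gabrielov, Intersection matrices for certain singularities, Funct. Anal. Appl. {\bf 7} (1973), 182--193.

\bibitem{HL} H. Hamm, L\^e D\~ung Tr\'ang, Un th\'eor\`eme de Zariski du type de Lefschetz, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 6} (1973), 317--355.

\bibitem{KhS} S. Khoroshkin, V. Schechtman, Non-resonance $D$-modules over arrangements of hyperplanes, arXiv:math/9801134.

\bibitem{KoS} T. Koberda, A. Suciu, Graphic arrangement groups are torsion-free and residually finite, arXiv:2612.21043.

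\bibitem{Lo} M. L\"onne, Fundamental group of discriminant complements of Brieskorn--Pham polynomials, C. R. Math. Acad. Sci. Paris {\bf 345} (2007), 93--96.

\bibitem{Mi} J. Milnor, Link groups, Ann. of Math. {\bf 59} (1954), 177--195.

\bibitem{Ro} J.-E. Roos, The homotopy Lie algebra of a complex hyperplane arrangement is not necessarily finitely presented, Exp. Math. {\bf 17} (2008), 129--143; arXiv:math/0610126.

\bibitem{ST} M. Sebastiani, R. Thom, Un r\'esultat sur la monodromie, Invent. Math. {\bf 13} (1971), 90--96.

\bibitem{Se} D. Segal, Polycyclic groups, Cambridge University Press, 1983.

\bibitem{Ve} J.-L. Verdier, Stratifications de Whitney et th\'eor\`eme de Bertini--Sard, Invent. Math. {\bf 36} (1976), 295--312.

\end{thebibliography}
\end{document}
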